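\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cond}[Thm]{Condition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Setting}[Thm]{Setting}
\numberwithin{equation}{section}

\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mfs}{\mathfrak{s}}
\newcommand{\msp}{\mathsf{p}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
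\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ratmap}{\dashrightarrow}

\title[Stable birational types of Fano varieties]{Fano varieties determined by their stable birational types in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every characteristic $p>0$ and every dimension $n \ge 3p-2$, we construct a versal family of smooth Fano varieties of Picard number one, with positive dimensional moduli, in which two members are stably birational if and only if they are isomorphic.
This holds for all members, including those defined over finite fields.
Moreover each member is the only smooth projective variety of Picard number one, of any dimension, in its stable birational class.
\end{abstract}

\maketitle

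\section{Introduction} \label{sec:intro}

Two varieties $V$ and $W$ are \emph{stably birational} if $V \times \mbP^a$ is birational to $W \times \mbP^b$ for some $a, b \ge 0$.
We study the problem of deciding which members of a family of Fano varieties are stably birational to each other.
For birational equivalence, the model answer is the theorem of Iskovskikh and Manin \cite{IM}: birational smooth quartic threefolds are isomorphic.
One can ask whether there is a deformation family of smooth Fano varieties, with nontrivial moduli, for which the same statement holds for stable birational equivalence.
We show that such families exist in every positive characteristic.

Throughout the paper $k$ is an algebraically closed field of characteristic $p > 0$.
The case $k = \overline{\mbF}_p$ is allowed.

\begin{Thm} \label{mainthm1}
Let $n \ge 3p-2$ and set $r = \binom{n+p+1}{n} + n + 1$.
There exist a dense open subset $U \subset \mbP^r$, a finite group $G$ acting on $U$, and a smooth projective family $\{X_f\}_{f \in U}$ of $n$-dimensional Fano varieties of Picard number one, versal at every point of $U$, such that the following are equivalent for any $f, g \in U(k)$.
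\begin{enumerate}
\item $X_f$ and $X_g$ are stably birational.
\item $X_f$ and $X_g$ are isomorphic.
\item $f$ and $g$ lie in the same $G$-orbit.
\end{enumerate}
\end{Thm}

Thus the stable birational types occurring in the family are parametrized by the $r$-dimensional variety $U/G$.
For $p = 2$ the first case is a $40$-dimensional family of fourfolds.
We can also compare a member with varieties outside the family.

\begin{Thm} \label{mainthm2}
Let $X$ be any member of the family in \emph{Theorem \ref{mainthm1}}, let $V$ be a variety, and let $\varphi \colon V \times \mbP^b \ratmap X \times \mbP^a$ be a birational map.
\begin{enumerate}
\item The map $\varphi$ lies over a dominant rational map $\psi \colon V \ratmap X$ whose generic fiber is stably rational over $k(X)$.
In particular $\dim V \ge n$, and $\psi$ is birational if $\dim V = n$.
\item If $V$ is smooth and projective of Picard number one, then $\psi$ is an isomorphism.
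\end{enumerate}
Consequently $\Bir (X \times \mbP^a) \cong \Bir (\mbP^a_{k(X)}) \rtimes \Aut (X)$ for every $a \ge 0$.
The group $\Bir (X) = \Aut (X)$ is finite, and it is trivial for a general member.
\end{Thm}

Separable dominant maps between members are equally rigid.
As a result, the members generate a free commutative monoid of stable birational types.

\begin{Thm} \label{mainthm3}
The following hold for the family in \emph{Theorem \ref{mainthm1}}.
\begin{enumerate}
\item Every separable dominant rational map $X_f \times \mbP^a \ratmap X_g$ is the projection to $X_f$ followed by an isomorphism.
\item If $X_{f_1} \times \cdots \times X_{f_s}$ is stably birational to $X_{g_1} \times \cdots \times X_{g_t}$, then $s = t$ and, after reordering, $X_{f_i} \cong X_{g_i}$ for all $i$.
\end{enumerate}
\end{Thm}

\begin{Cor} \label{maincor}
Fix $p$ and $n \ge 3p-2$, and let $q$ run through the powers of $p$.
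There are at least $q^r/|G| - O(q^{r-1})$ smooth Fano $n$-folds over $\mbF_q$, all in one deformation family, no two of which are stably birational over $\overline{\mbF}_q$.
\end{Cor}

We recall what was known.
Stable irrationality has now been proved for very general complex hypersurfaces of degree at least $4$ in every dimension, by Hotchkiss \cite{Hot} and by B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ}.
Variation of the stable birational type was studied by Shinder \cite{Shi}, and by Schreieder \cite{Sch} in positive characteristic.
They give conditions under which two very general hypersurfaces are not stably birational to each other.
See \cite{Voi} for recent work on Fano threefolds.
Arguments by degeneration apply to very general members, and they give no information about members over $\overline{\mbF}_p$.
Special members can really behave differently: some families with stably irrational very general member contain smooth rational or stably rational members \cite{HPT,TZ}.
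To our knowledge, Theorem \ref{mainthm1} gives the first non-isotrivial versal family of smooth Fano varieties in which every member is shown to be determined by its stable birational type.

Our proof uses differential forms.
Koll\'ar \cite{Kol} discovered that inseparable covers can be Fano and still carry an ample subsheaf of $\Omega^{n-1}$, and Totaro \cite{Tot} applied these forms to stable rationality.
The idea of recovering a variety from such a subsheaf was used by Chen, Ji and Stapleton \cite{CJS} to control birational automorphisms of Koll\'ar's covers, which are singular.
Section \ref{sec:rigid} is a stable version of that idea.
The closest precedent for our construction is due to Waldron and Witaszek \cite{WW}.
They found a smooth Fano fourfold in characteristic $2$ with an ample subsheaf of $\Omega^1$, as a divisor on the quotient of a cubic cone by the derivation $\sum x_i^2\, \partial/\partial x_i$.
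Quotients by similar derivations appear in \cite{Hir,Mad}.
We let the same derivation act on projective space in arbitrary positive characteristic, and we determine all isomorphisms and all small deformations of the resulting varieties.

The method is specific to positive characteristic, and we prove nothing about the corresponding question in characteristic zero.

\section{Preliminaries}

Varieties are integral, and points are closed unless otherwise stated.
A \emph{general} point is a point of a suitable dense Zariski open subset.
A dominant rational map $V \ratmap W$ is \emph{separable} if $k(V)/k(W)$ is separable, or equivalently, if the pullback of rational $1$-forms is injective.
We write $\Omega_V = \Omega^1_{V/k}$.

\subsection{Tensor forms}

For a smooth projective variety $V$ and $j \ge 0$, we set
\[
T^j (V) = H^0 (V, \Omega_V^{\otimes j}) \subset \Omega_{k(V)/k}^{\otimes j}.
\]
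The next lemma is classical.

\begin{Lem} \label{lem:tensor}
Let $V$ and $W$ be smooth projective varieties, and suppose that the function fields of $V \times \mbP^b$ and $W \times \mbP^a$ are identified with a field $K$.
Then $T^j (V) = T^j (W)$ as subspaces of $\Omega_{K/k}^{\otimes j}$.
\end{Lem}

\begin{proof}
A birational map of smooth projective varieties and its inverse are both defined outside closed subsets of codimension at least $2$.
Sections of vector bundles extend across such subsets, so $T^j (V \times \mbP^b) = T^j (W \times \mbP^a)$.
The Euler sequence shows that $T^i$ of a projective space vanishes for $i > 0$.
The K\"unneth formula now gives $T^j (V \times \mbP^b) = T^j (V)$, and likewise for $W$.
\end{proof}

\subsection{Quotients by foliations of rank one}

We use the following standard facts.

\begin{Lem}[{\cite[Theorem 27.3]{Mat}}] \label{lem:slice}
Let $D$ be a derivation of an $\mbF_p$-algebra $B$ with $D^p = 0$, and let $w \in B$ satisfy $D w = 1$.
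Then $1, w, \dots, w^{p-1}$ is a basis of $B$ over the subring $\ker D$.
\end{Lem}

\begin{Thm}[\cite{RS,Eke}] \label{thm:quot}
Let $V$ be a smooth variety and $\mcF \subset T_V$ a line subbundle closed under $p$-th powers.
The functions killed by $\mcF$ form the structure sheaf of a smooth variety $Q = V/\mcF$, and the natural morphism $\pi \colon V \to Q$ is a finite flat universal homeomorphism of degree $p$.
If $\delta$ is a local generator of $\mcF$ and $v$ is a local function such that $\delta v$ is invertible, then $1, v, \dots, v^{p-1}$ is a local basis of $\mcO_V$ over $\mcO_Q$.
\end{Thm}

\begin{Lem} \label{lem:seq}
In the situation of \emph{Theorem \ref{thm:quot}}, there is a line subbundle $\mcL_Q \subset \Omega_Q$, locally generated by $d b$ where $b = v^p \in \mcO_Q$, and there is an exact sequence of vector bundles
\begin{equation} \label{eq:seq}
0 \to \pi^* \mcL_Q \to \pi^* \Omega_Q \to \Omega_V \to \mcF^{-1} \to 0.
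\end{equation}
We have $\pi^* \mcL_Q \cong \mcF^{-p}$ and $\pi^* \omega_Q \cong \omega_V \otimes \mcF^{1-p}$.
\end{Lem}

\begin{proof}
Locally $\mcO_V = \mcO_Q [v]/(v^p - b)$, so that $\Omega_V = (\pi^* \Omega_Q/\mcO_V\, d b) \oplus \mcO_V\, d v$.
Since $V$ is smooth, $d b$ vanishes nowhere.
If $v' = \sum c_i v^i$ with $c_i \in \mcO_Q$ is another choice, then $b' = \sum c_i^p b^i$ and
\[
d b' = \Big( \sum i c_i v^{i-1} \Big)^p d b = (\delta v'/\delta v)^p\, d b.
\]
Hence the forms $d b$ generate a line subbundle $\mcL_Q$, and \eqref{eq:seq} is exact.
The images of $d v$ and $d v'$ in $\mcF^{-1}$ differ by the factor $\delta v'/\delta v$, which gives $\pi^* \mcL_Q \cong \mcF^{-p}$.
The last formula follows by taking determinants.
\end{proof}

We also need the Grothendieck--Lefschetz theorem in the following form \cite[Expos\'e XII, Corollaire 3.7]{SGA2}: if $Y \subset \mbP^{n+1}$ is a hypersurface, possibly singular, and $n \ge 3$, then $\Pic (Y) = \mbZ \cdot \mcO_Y (1)$.

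\subsection{Outline of the proofs}

We take the quotient $Q$ of $\mbP^{n+1}$, with finitely many points removed, by a foliation $\mcF \cong \mcO (-1)$.
Our varieties are the smooth complete divisors $X \subset Q$ in a suitable linear system.
The inverse image of $X$ is a hypersurface $Y \subset \mbP^{n+1}$.
The argument has three parts.
\begin{enumerate}
\item The sheaf $\mcL_Q|_X$ is an ample subsheaf of $\Omega_X$.
This allows us to recover $X$ from its stable birational type.
\item It is the only saturated ample invertible subsheaf of $\Omega_X$.
This allows us to recover $Y$ and $\mcF$ from $X$.
\item We have $H^1 (X, T_Q|_X) = 0$.
This is the main step in proving versality.
\end{enumerate}

\section{Ample subsheaves of the cotangent bundle} \label{sec:rigid}

In this section $X$ is a smooth projective variety of positive dimension which satisfies the following.

\begin{Cond} \label{cond}
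There is an ample invertible subsheaf $\mcL \subset \Omega_X$ which is a subbundle outside a closed subset of codimension at least $2$.
\end{Cond}

\subsection{Maps from products}

\begin{Lem} \label{lem:factor}
Let $A$ be a smooth variety, $B$ a smooth projective variety, and $\varphi \colon A \times B \ratmap X$ a rational map with domain of definition $W$.
Let $\mcG$ be a vector bundle on $A \times B$ whose restriction to each fiber $\{a\} \times B$ is a subsheaf of a trivial bundle.
If there is a nonzero homomorphism $\varphi^* \mcL \to \mcG|_W$, then $\varphi$ factors through the projection to $A$.
\end{Lem}

\begin{proof}
Let $a \in A$ be general and set $W_a = W \cap (\{a\} \times B)$.
The complement of $W_a$ in $B$ has codimension at least $2$, so $H^0 (W_a, \mcO) = k$.
The given homomorphism is nonzero on $W_a$, and therefore $\varphi^* \mcL^{-1}|_{W_a}$ has a nonzero section $\sigma$.
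Choose $j$ such that $\mcL^j$ is very ample.
For each $s \in H^0 (X, \mcL^j)$, the function $\sigma^j \varphi^* s$ on $W_a$ is constant.
Hence the sections $\varphi^* s|_{W_a}$ span a vector space of dimension one, and $\varphi$ is constant on $W_a$.

Choose $b \in B$ such that $A \times \{b\}$ meets $W$.
The rational maps $\varphi$ and $(a, y) \mapsto \varphi (a, b)$ agree at general points, so they are equal.
\end{proof}

\begin{Prop} \label{prop:factor}
Let $V$ be any variety.
Every separable dominant rational map $\varphi \colon V \times \mbP^b \ratmap X$ factors through the projection to $V$.
\end{Prop}

\begin{proof}
We may replace $V$ by its smooth locus.
By separability, the map $\varphi^* \mcL \to \Omega_{V \times \mbP^b}$ is nonzero.
The restriction of $\Omega_{V \times \mbP^b}$ to a fiber over $V$ is $\mcO^{\oplus \dim V} \oplus \Omega_{\mbP^b}$, and $\Omega_{\mbP^b} \subset \mcO (-1)^{\oplus (b+1)} \subset \mcO^{\oplus (b+1)}$.
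Thus Lemma \ref{lem:factor} applies.
\end{proof}

\subsection{The stable birational class}

\begin{Prop} \label{prop:rigid}
Let $V$ be a variety and $\varphi \colon V \times \mbP^b \ratmap X \times \mbP^a$ a birational map.
Then $\varphi$ lies over a dominant rational map $\psi \colon V \ratmap X$ whose generic fiber is stably rational over $k(X)$.
If $V$ is smooth and projective of Picard number one, then $\psi$ is an isomorphism.
\end{Prop}

\begin{proof}
Let $K$ be the common function field of the two products.
Proposition \ref{prop:factor} gives $k (X) \subset k (V) \subset K$.
The field $K$ is purely transcendental over each of the two subfields, which proves the first assertion.

Suppose that $V$ is smooth and projective of Picard number one.
Let $\theta \in \Omega_{k(X)/k}$ be a nonzero rational section of $\mcL$.
It remains nonzero in $\Omega_{K/k}$, and hence in $\Omega_{k(V)/k}$.
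Let $\mcM \subset \Omega_V$ be the saturated subsheaf of rank one which has $\theta$ as a rational section.
It is reflexive, hence invertible, and it is a subbundle outside codimension $2$.
Using $\theta$ to trivialize $\mcL$ and $\mcM$ at the generic points, we have
\[
\begin{split}
H^0 (X, \mcL^j) &= \{\, h \in k (X) \mid h \theta^{\otimes j} \in T^j (X) \,\}, \\
H^0 (V, \mcM^j) &= \{\, h \in k (V) \mid h \theta^{\otimes j} \in T^j (V) \,\}.
\end{split}
\]
By Lemma \ref{lem:tensor}, $T^j (X) = T^j (V)$.
Moreover, if $h \in K$ and $h \theta^{\otimes j} \in \Omega_{k(X)/k}^{\otimes j}$, then $h \in k (X)$.
Therefore the two displayed subspaces of $K$ coincide for every $j \ge 0$.

In particular $h^0 (V, \mcM^j) \ge 2$ for some $j > 0$.
Since $V$ has Picard number one, $\mcM$ is ample.
It follows that
\[
V = \Proj \bigoplus_{j \ge 0} H^0 (V, \mcM^j) = \Proj \bigoplus_{j \ge 0} H^0 (X, \mcL^j) = X.
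\]
This identification induces the given inclusion $k (X) \subset k (V)$, so it is $\psi$.
\end{proof}

\section{Construction of the family} \label{sec:constr}

For the rest of the paper we work in the following setting.
The results of Section \ref{sec:intro} correspond to $m = 2$.

\begin{Setting} \label{setting}
\leavevmode
\begin{itemize}
\item $m \ge 2$ is an integer, $d = m p$ and $n \ge d + p - 2$. In particular $n \ge 4$.
\item $S = \bigoplus S_j = k [x_0, \dots, x_{n+1}]$ and $P = \Proj S = \mbP^{n+1}$.
\item $D = \sum x_i^2 \partial_i$ and $E = \sum x_i \partial_i$, where $\partial_i = \partial/\partial x_i$.
\item $R = \{\, f \in S_d \mid D f = 0 \,\}$, and $\mbP (R)$ is the space of lines in $R$.
\item $\Sigma \subset P$ is the finite set of points which can be written with all coordinates in $\{0, 1\}$, and $P^{\circ} = P \setminus \Sigma$.
\end{itemize}
\end{Setting}

We have $D^j x_i = j!\, x_i^{j+1}$.
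Since $D^p$ is a derivation, it follows that $D^p = 0$.
Note also that $R$ contains the $p$-th power of every form of degree $m$.

\subsection{The ambient quotient}

The derivation $D$ raises degrees by one, so it defines a section $\delta \in H^0 (P, T_P (1))$.
This section vanishes at $(a_0 : \cdots : a_{n+1})$ if and only if the vector $(a_i^2)$ is a multiple of $(a_i)$.
Thus its zero set is $\Sigma$, and it defines a line subbundle
\[
\mcF \subset T_{P^{\circ}}, \qquad \mcF \cong \mcO_{P^{\circ}} (-1).
\]
Where a linear form $\ell$ is nonzero, $\mcF$ is generated by $\ell^{-1} D$.
Hochschild's formula $(c D)^p = c^p D^p + (c D)^{p-1} (c) \cdot D$, applied to $c = \ell^{-1}$, shows that $\mcF$ is closed under $p$-th powers.
Let $\pi \colon P^{\circ} \to Q = P^{\circ}/\mcF$ be the quotient.
By Lemma \ref{lem:seq},
\begin{equation} \label{eq:degrees}
\pi^* \mcL_Q \cong \mcO (p), \qquad \pi^* \omega_Q \cong \mcO (p - n - 3).
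\end{equation}

For a nonzero $f \in R$, the functions $f/x_i^d$ are killed by $\mcF$.
They are local equations of an effective Cartier divisor $X_f \subset Q$.
If $Y_f \subset P$ denotes the hypersurface $(f = 0)$, then $\pi^{-1} (X_f) = Y_f \cap P^{\circ}$ as schemes.

\begin{Def}
Let $U \subset \mbP (R)$ be the set of $f$ such that $Y_f \cap \Sigma = \emptyset$ and $X_f$ is smooth.
\end{Def}

The first condition is open.
Over the locus where it holds, the family of the $X_f$ is proper, because it is the image of the family of the $Y_f$.
Hence $U$ is open.

\subsection{Smooth members}

Let $\Lambda = k [D]/(D^p)$.
We let $D$ act on tensor products of $\Lambda$-modules by the Leibniz rule.
Since $\Lambda$ is a finite dimensional Hopf algebra, the tensor product of a free module with any module is free, and free modules are injective.

\begin{Lem} \label{lem:dim}
The graded $\Lambda$-module $S_+ = \bigoplus_{j > 0} S_j$ is free, and
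\[
\dim \mbP (R) = \sum_{j=0}^{m-1} \binom{n + 1 + j p}{n}.
\]
\end{Lem}

\begin{proof}
In one variable we have $D x^i = i x^{i+1}$.
Hence $k [x]$ is the direct sum of $k$ and the free modules spanned by $x^{j p + 1}, \dots, x^{j p + p}$ for $j \ge 0$.
Taking tensor products, we see that $S_+$ is free.

Let $\gamma (t)$ be the generating series of a homogeneous $\Lambda$-basis of $S_+$.
Then $\gamma (t) (1 + t + \cdots + t^{p-1}) = (1-t)^{-n-2} - 1$, that is,
\[
\gamma (t) = \frac{(1-t)^{-n-1} - 1 + t}{1 - t^p}.
\]
A basis element of degree $e$ contributes one dimension to $\ker D$, in degree $e + p - 1$.
Thus $\dim R$ is the coefficient of $t^{(m-1) p + 1}$ in $\gamma (t)$, which exceeds the stated sum by one.
\end{proof}

\begin{Lem} \label{lem:bertini}
The set $U$ is nonempty.
\end{Lem}

\begin{proof}
Let $\msp \in P^{\circ}$ be represented by $a \in k^{n+2}$, and let $\ell$ be a linear form with $\ell (a) = 1$.
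Let $\mfm$ be the maximal ideal of $\mcO_{Q, \pi (\msp)}$.
We claim that the map
\begin{equation} \label{eq:jet}
R \to \mcO_{Q, \pi (\msp)}/\mfm^2, \qquad f \mapsto f/\ell^d,
\end{equation}
is surjective.
Its image contains $1$, because $\ell^d \in R$.
By \eqref{eq:seq}, the space $\mfm/\mfm^2$ is an extension of the annihilator of $\mcF (\msp)$ in $\Omega_P (\msp)$ by the fiber of $\mcL_Q$.
We treat these two pieces in turn.

The vector $\xi = (a_i^2)$ is not a multiple of $a$, so there is a linear form $\lambda$ with $\lambda (a) = 0$ and $\lambda (\xi) = 1$.
For $v = \lambda/\ell$, the function $\ell^{-1} D v$ takes the value $1$ at $\msp$.
By Lemma \ref{lem:seq}, the image $v^p$ of $\lambda^p \ell^{d-p} \in R$ spans the fiber of $\mcL_Q$.

The annihilator of $\mcF (\msp)$ consists of the differentials of the functions $\mu/\ell$, where $\mu$ is a linear form with $\mu (a) = \mu (\xi) = 0$.
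For such a form $\mu$, set
\[
f = D^{p-1} (\ell^{d - 2p + 1} \lambda^{p-1} \mu) \in R.
\]
Let $\mfn \subset S$ be the maximal ideal of $a$, and let $\partial_{\xi}$ be the constant derivation in the direction $\xi$.
The derivation $D - \partial_{\xi}$ vanishes at $a$, so it preserves every power of $\mfn$.
Since $\ell^{d-2p+1} \lambda^{p-1} \mu \equiv \lambda^{p-1} \mu$ modulo $\mfn^{p+1}$, we obtain
\[
f \equiv \partial_{\xi}^{p-1} (\lambda^{p-1} \mu) = (p-1)!\, \mu = - \mu \pmod{\mfn^2}.
\]
Thus $f/\ell^d$ lies in $\mfm$, and its image in $\Omega_P (\msp)$ is the differential of $-\mu/\ell$.
This proves the claim.

By the claim, being singular at a given point of $Q$ imposes $n + 2$ independent conditions on $X_f$.
Since $\dim Q = n + 1$, a general $X_f$ is smooth.
A general $Y_f$ misses $\Sigma$, because $\Sigma$ is finite and $x_i^d \in R$ for all $i$.
\end{proof}

\subsection{Properties of the members}

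Fix any $f \in U$.
We write $X = X_f$, $Y = Y_f$ and $\mcL = \mcL_Q|_X$, and we keep the notation $\pi$ for the finite flat morphism $Y \to X$ of degree $p$.

\begin{Prop} \label{prop:member}
The following hold.
\begin{enumerate}
\item $X$ is a smooth Fano variety of dimension $n$ and Picard number one.
\item $Y$ is a normal variety with at most finitely many singular points.
\item $X$ satisfies \emph{Condition \ref{cond}} with the natural map $\mcL \to \Omega_X$, and the self-intersection number of $\mcL$ is $p^{n-1} d$.
\end{enumerate}
\end{Prop}

\begin{proof}
The smooth proper scheme $X$ is connected, because $Y$ is.
By \eqref{eq:degrees} and adjunction,
\[
\pi^* \mcL \cong \mcO_Y (p), \qquad \pi^* \omega_X^{-1} \cong \mcO_Y (n + 3 - d - p).
\]
Both sheaves are ample and $\pi$ is finite and surjective, so $\mcL$ and $\omega_X^{-1}$ are ample.
The self-intersection number of $\mcL$ is $p^n d/\deg \pi = p^{n-1} d$.
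Pullback by $\pi$ is injective on numerical classes and $\Pic (Y) \cong \mbZ$, so $X$ has Picard number one.

Locally $\mcO_Y = \mcO_X [v]/(v^p - b)$, where $d b$ is the image of a generator of $\mcL$.
Hence the singular locus $Z$ of $Y$, taken with its reduced structure, is the inverse image of the zero set of $\mcL \to \Omega_X$.
Along $Z$, the line subbundle $\pi^* \mcL_Q$ of $\pi^* \Omega_Q$ therefore coincides with the pullback of the conormal bundle of $X$ in $Q$.
This gives $\mcO_Z (p) \cong \mcO_Z (-d)$, so $Z$ is finite.
Assertion (3) follows.
Finally $Y$ is connected, Cohen--Macaulay and regular in codimension one, so it is a normal variety.
\end{proof}

\section{Isomorphisms and deformations}

\subsection{Recovering the hypersurface}

We keep the notation of Proposition \ref{prop:member}.

\begin{Lem} \label{lem:unique}
Let $\mcM$ be an ample invertible sheaf on $X$.
Every homomorphism $\mcM \to \Omega_X$ factors through $\mcL$.
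\end{Lem}

\begin{proof}
We have $\pi^* \mcM \cong \mcO_Y (j)$ for some $j > 0$.
Let $Y^{\circ}$ be the smooth locus of $Y$.
Since $Y$ is Cohen--Macaulay of dimension at least $3$ and $Y \setminus Y^{\circ}$ is finite, $H^i (Y^{\circ}, \mcO (e)) = H^i (Y, \mcO (e))$ for $i \le 1$ and every $e$.
This group vanishes if $i = 1$, or if $i = 0$ and $e < 0$.
The conormal sequence
\[
0 \to \mcO_{Y^{\circ}} (-d) \to \Omega_P|_{Y^{\circ}} \to \Omega_{Y^{\circ}} \to 0
\]
and the inclusion $\Omega_P|_{Y^{\circ}} \subset \mcO_{Y^{\circ}} (-1)^{\oplus (n+2)}$ then give $H^0 (Y^{\circ}, \Omega_{Y^{\circ}} (-j)) = 0$.
Hence the composite $\pi^* \mcM \to \pi^* \Omega_X \to \Omega_Y$ vanishes on $Y^{\circ}$.
The local equation $v^p = b$ shows that the kernel of the second map is $\pi^* \mcL$.
Thus $\mcM$ maps into $\mcL$ at the generic point, and hence everywhere, because $\mcL$ is saturated.
\end{proof}

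\begin{Def}
Let $G \subset \Aut (P)$ be the group of projective transformations which preserve the line spanned by $\delta$ in $H^0 (P, T_P (1))$.
\end{Def}

The group $G$ permutes $\Sigma$, which contains a projective frame, so $G$ is finite.
It preserves $\mcF$ and therefore acts on $Q$.
A form $f \in S_d$ lies in $R$ if and only if $f/\ell^d$ is killed by $\mcF$, for any one nonzero linear form $\ell$.
Hence $G$ acts on $\mbP (R)$ and on $U$, and each $\alpha \in G$ induces an isomorphism $X_f \to X_{\alpha f}$.
The action on $\mbP (R)$ is faithful, because $R$ contains all the forms $\ell^d$.

\begin{Prop} \label{prop:iso}
Let $f, g \in U$.
Every isomorphism $X_f \to X_g$ is induced by a unique $\alpha \in G$ with $\alpha f = g$.
\end{Prop}

\begin{proof}
We first show that the cover $Y \to X$ is intrinsic to $X$.
By Lemma \ref{lem:unique}, the subsheaf $\mcL \subset \Omega_X$ is intrinsic.
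Set $K = k (X)$ and write $k (Y) = K (v)$, where $v^p = b \in K$ and $d b$ spans the generic fiber of $\mcL$.
Elements of $K$ are $p$-independent if and only if their differentials are linearly independent.
Therefore
\[
k (Y)^p = K^p (b) = \{\, c \in K \mid d c \in K \cdot d b \,\}.
\]
Thus $k (Y) \subset K^{1/p}$ is determined by $\mcL$.
By Proposition \ref{prop:member}, $Y$ is the normalization of $X$ in this field.

It follows that an isomorphism $X_f \to X_g$ lifts to an isomorphism $Y_f \to Y_g$.
The lift preserves the ample generator $\mcO (1)$ of the Picard group, whose space of sections is $S_1$.
Hence it is the restriction of some $\alpha \in \Aut (P)$, and $\alpha f = g$ in $\mbP (S_d)$.

On the smooth locus of $Y$, the kernel of $T_Y \to \pi^* T_X$ is $\mcF|_Y$.
Consequently the sections $\alpha_* \delta$ and $\delta$ of $T_P (1)$ span the same line along $Y_g$.
Neither vanishes at any point of $Y_g$, so $\alpha_* \delta - c \delta$ vanishes on $Y_g$ for some $c \in k^{\times}$.
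Since $d \ge 4$, we have $H^0 (P, T_P (1-d)) = 0$.
Thus $\alpha_* \delta = c \delta$ and $\alpha \in G$.

For uniqueness, note that $\pi$ is bijective and that a projective transformation fixing every point of the irreducible hypersurface $Y_f$ of degree $d > 1$ is the identity.
\end{proof}

\begin{Prop} \label{prop:sep}
Let $f, g \in U$.
Every separable dominant rational map $\varphi \colon X_f \ratmap X_g$ is an isomorphism.
\end{Prop}

\begin{proof}
Let $\mcL_f$ and $\mcL_g$ be the distinguished subsheaves on $X_f$ and $X_g$, and let $W$ be the domain of definition of $\varphi$.
The sheaf $\varphi^* \mcL_g$ on $W$ extends to an invertible sheaf $\mcM$ on $X_f$.
The map $\varphi^* \mcL_g \to \Omega_W$ is nonzero and extends to $\mcM \to \Omega_{X_f}$.
Some positive power of $\mcM$ has two independent sections, so $\mcM$ is ample.
By Lemma \ref{lem:unique}, $\mcM \subset \mcL_f$.

Let $\Gamma$ be the closure of the graph of $\varphi$, with projection $\tau \colon \Gamma \to X_g$.
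Restriction to $W \subset \Gamma$ gives
\[
h^0 (X_g, \tau_* \mcO_{\Gamma} \otimes \mcL_g^j) = h^0 (\Gamma, \tau^* \mcL_g^j) \le h^0 (X_f, \mcM^j) \le h^0 (X_f, \mcL_f^j).
\]
The sheaf $\tau_* \mcO_{\Gamma}$ has rank $\deg \varphi$.
Comparing leading terms as $j \to \infty$, we obtain $(\deg \varphi)\, p^{n-1} d \le p^{n-1} d$.
Thus $\varphi$ is birational, and it is an isomorphism by Proposition \ref{prop:rigid}.
\end{proof}

\subsection{Versality}

We grade $\Der (S) = \bigoplus S \partial_i$ so that $\partial_i$ has degree $-1$, and we make it a $\Lambda$-module through $\xi \mapsto [D, \xi]$.
We have
\[
[D, h D] = (D h) D, \qquad [D, h E] = (D h) E - h D
\]
for $h \in S$.
Hence $M = \Der (S)/(S E \oplus S D)$ is a graded $\Lambda$-module.

\begin{Lem} \label{lem:module}
The sequence $M_0 \xrightarrow{\ D\ } M_1 \xrightarrow{\ D^{p-1}\ } M_p$ is exact.
\end{Lem}

\begin{proof}
In one variable, $[x^2 \partial, x^j \partial] = (j-2) x^{j+1} \partial$.
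Hence $k [x] \partial$ is the direct sum of the submodule spanned by $\partial, x \partial, x^2 \partial$ and the free submodules spanned by $x^{j p + 3} \partial, \dots, x^{j p + p + 2} \partial$ for $j \ge 0$.
As a $\Lambda$-module, $S \partial_i$ is the tensor product of $k [x_i] \partial_i$ with the modules $k [x_l]$ for $l \ne i$.
Each $k [x_l]$ is the direct sum of $k$ and a free module.
It follows that $\Der (S)$ is the direct sum of a free module and
\[
\mfs = \bigoplus_i (k\, \partial_i \oplus k\, x_i \partial_i \oplus k\, x_i^2 \partial_i).
\]

The submodule $S E \oplus S D$ is the direct sum of $k E \oplus k D \subset \mfs$ and $S_+ E \oplus S_+ D$.
The latter is an extension of $S_+$ by $S_+$, so it is free by Lemma \ref{lem:dim}.
Free modules are injective, and hence $M$ and $\mfs/(k E \oplus k D)$ are isomorphic up to free graded summands.
They therefore have the same graded space $\ker D^{p-1}/\im D$.
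The degree one part of $\mfs$ is spanned by the elements $x_i^2 \partial_i = - [D, x_i \partial_i]$, so this space vanishes in degree one.
\end{proof}

\begin{Lem} \label{lem:H1}
For every $f \in U$ we have $H^1 (X, T_Q|_X) = 0$.
\end{Lem}

\begin{proof}
Since $D (-1/x_i) = 1$, Lemma \ref{lem:slice} applies to $S [x_i^{-1}]$ and to its quotient by $f$.
Taking homogeneous parts, we obtain an exact sequence of $\mcO_X$-modules
\begin{equation} \label{eq:resol}
0 \to \mcO_X \to \pi_* \mcO_Y \xrightarrow{\ D\ } \pi_* \mcO_Y (1) \xrightarrow{\ D^{p-1}\ } \pi_* \mcO_Y (p).
\end{equation}
Set $\mcE = \pi^* (T_Q|_X)$ and tensor \eqref{eq:resol} with $T_Q|_X$.
We see that it suffices to prove that $H^1 (Y, \mcE) = 0$ and that
\begin{equation} \label{eq:global}
H^0 (Y, \mcE) \xrightarrow{\ D\ } H^0 (Y, \mcE (1)) \xrightarrow{\ D^{p-1}\ } H^0 (Y, \mcE (p))
\end{equation}
is exact.

Let $\mcG = (T_{P^{\circ}}/\mcF)|_Y$.
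The Euler sequence and the dual of \eqref{eq:seq} give exact sequences
\[
\begin{gathered}
0 \to \mcO_Y \oplus \mcO_Y (-1) \xrightarrow{\ (E, D)\ } \mcO_Y (1)^{\oplus (n+2)} \to \mcG \to 0, \\
0 \to \mcG \to \mcE \to \mcO_Y (-p) \to 0.
\end{gathered}
\]
We have $H^i (Y, \mcO_Y (j)) = 0$ for $i = 1, 2$ and all $j$, and hence $H^1 (Y, \mcE) = 0$.
Since $p + 1 < d$, the first sequence gives $H^0 (Y, \mcG (j)) = M_j$ for $0 \le j \le p$.
The second shows that the inclusion $M_j \subset H^0 (Y, \mcE (j))$ is an equality for $j = 0, 1$.

These inclusions are compatible with $D$.
Indeed, a local section of $\mcE (j)$ is a derivation from $\mcO_Q$ to $\mcO_Y (j)$, and $D$ acts on it by composition.
The section attached to $\xi \in \Der (S)$ is obtained by restricting $\xi$ to $\mcO_Q$, where $D \circ \xi = [D, \xi]$.
The exactness of \eqref{eq:global} now follows from Lemma \ref{lem:module}.
\end{proof}

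\begin{Prop} \label{prop:versal}
The family $\{X_f\}_{f \in U}$ is versal at every point of $U$.
\end{Prop}

\begin{proof}
A smooth projective family over a smooth base is versal at a point where its Kodaira--Spencer map is surjective (see \cite[Section 2.5]{Ser}).
In our case this map is the composite
\[
R/k f \to H^0 (X, N_{X/Q}) \to H^1 (X, T_X).
\]
The second arrow is surjective by Lemma \ref{lem:H1}.

By \eqref{eq:resol}, the sections of $N_{X/Q}$ are the sections of $\mcO_Y (d)$ killed by $D$.
Such a section is represented by some $h \in S_d$ with $D h = \ell f$, where $\ell = \sum c_i x_i$ is a linear form.
Applying $D^{p-1}$, we obtain $0 = f D^{p-1} \ell = - f \sum c_i x_i^p$.
Hence $\ell = 0$ and $h \in R$, so the first arrow is surjective as well.
\end{proof}

\subsection{Proofs of the main results}

We take $m = 2$.
The condition on $n$ in Setting \ref{setting} becomes $n \ge 3p - 2$, and $\dim \mbP (R) = r$ by Lemma \ref{lem:dim}.

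\begin{proof}[Proof of \emph{Theorem \ref{mainthm1}}]
By Lemma \ref{lem:bertini} and Propositions \ref{prop:member} and \ref{prop:versal}, the varieties $X_f$ form a versal family of smooth Fano $n$-folds of Picard number one over the dense open subset $U \subset \mbP^r$.
Every member satisfies Condition \ref{cond}.
Thus (1) implies (2) by Proposition \ref{prop:rigid}, and (2) implies (3) by Proposition \ref{prop:iso}.
Finally (3) implies (1), because elements of $G$ induce isomorphisms between members.
\end{proof}

\begin{proof}[Proof of \emph{Theorem \ref{mainthm2}}]
Assertions (1) and (2) follow from Proposition \ref{prop:rigid}.
Note that $k (X)$ is algebraically closed in $k (X \times \mbP^a)$, so $k (V) = k (X)$ when $\dim V = n$.

By (2), every birational automorphism of $X \times \mbP^a$ lies over an automorphism of $X$.
This defines a split surjection $\Bir (X \times \mbP^a) \to \Aut (X)$ with kernel $\Bir (\mbP^a_{k(X)})$.
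By Proposition \ref{prop:iso}, $\Aut (X_f)$ is the stabilizer of $f$ in $G$.
It is finite, and it is trivial for general $f$ because $G$ acts faithfully on $\mbP (R)$.
\end{proof}

\begin{proof}[Proof of \emph{Theorem \ref{mainthm3}}]
Assertion (1) follows from Propositions \ref{prop:factor} and \ref{prop:sep}.

For (2), set $V = X_{f_1} \times \cdots \times X_{f_s}$, and let $K$ be the common function field of the two stabilized products.
By Proposition \ref{prop:factor}, the inclusion $k (X_{g_j}) \subset K$ comes from a separable dominant rational map $\varphi_j \colon V \ratmap X_{g_j}$.
The homomorphism
\[
\varphi_j^* \mcL_{g_j} \to \Omega_V = \bigoplus_i \mathrm{pr}_i^* \Omega_{X_{f_i}}
\]
has a nonzero component, say for $i = i (j)$.
By Lemma \ref{lem:factor}, $\varphi_j$ factors through $X_{f_{i(j)}}$.
By Proposition \ref{prop:sep}, the induced map $X_{f_{i(j)}} \ratmap X_{g_j}$ is an isomorphism, so $k (X_{g_j}) = k (X_{f_{i(j)}})$ inside $K$.
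The subfields $k (X_{g_j})$ are pairwise distinct, and hence $j \mapsto i (j)$ is injective.
Thus $t \le s$.
By symmetry $s = t$, and $j \mapsto i (j)$ is the required reordering.
\end{proof}

\begin{proof}[Proof of \emph{Corollary \ref{maincor}}]
Take $k = \overline{\mbF}_p$.
The derivation $D$, the space $R$ and the variety $Q$ are defined over $\mbF_p$.
Hence $X_f$ is defined over $\mbF_q$ whenever $f$ is.
The complement of $U$ lies in a fixed hypersurface of $\mbP^r$, so $U$ contains $q^r + O (q^{r-1})$ points of $\mbP^r (\mbF_q)$.
By Theorem \ref{mainthm1}, at most $|G|$ of them give any one stable birational type over $k$.
\end{proof}

\begin{Rem}
The same proofs apply to every $m \ge 2$ with $(m+1) p \le n + 2$.
Each such $m$ gives a family satisfying all the results of Section \ref{sec:intro}, with $r$ replaced by the number in Lemma \ref{lem:dim}.
\end{Rem}

\end{document}
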